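\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sJ}{\mathsf J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ee}{\mathrm e}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tv}{\operatorname{tv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Cutoff for non reversible exclusion processes\\ with reactions and reservoirs}
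\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the symmetric exclusion process with several species, on the $d$-dimensional torus or on a cube in contact with reservoirs, superposed with an arbitrary local reaction with positive rates. We prove that if the hydrodynamic equation has a globally attracting, linearly stable steady state, then the system has cutoff with a bounded window. The mixing time is asymptotic to $\frac{d}{2\lambda}\log N$, where $\lambda$ is the gap of the linearized equation. The dimension is arbitrary, and we need no attractiveness, no reversibility, no smallness of the interaction and no information on the invariant measure. On the torus we also obtain cutoff when the stirring speed is a large constant. The proof shows that the discrete gradient of the semigroup follows the linearized hydrodynamic equation.
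\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Model}
In the reaction--diffusion systems of De Masi, Ferrari and Lebowitz \cite{DFL}, particles are stirred at high speed and change type at rates that depend on their neighbours. Such a system is kept out of equilibrium by the competition between the two mechanisms, and also by reservoirs if there are any. Its invariant measure is almost never known.

Let $S$ be a finite set of at least two species, one of which may stand for an empty site. Let $\cP\subset\R^S$ be the simplex of probability vectors, with vertices $\delta_a$. We consider two geometries.
\begin{itemize}
\item \emph{The torus:} $V=(\Z/N\Z)^d$ and $\D=(\R/\Z)^d$. We set $\kappa=0$.
\item \emph{The cube:} $V=\{1,\dots,N-1\}^d$ and $\D=[0,1]^d$. We fix a smooth map $p:\D\to\cP$. We let $\kappa(x)$ be the number of neighbours $y\in\Z^d\setminus V$ of $x$, and $p_x$ the average of $p(y/N)$ over these neighbours.
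\end{itemize}
The process $(\eta_t)$ on $S^V$ has generator
\begin{equation}\label{gen}
\begin{split}
Lf(\eta)={}&\nu\sum_{e}\big(f(\eta^e)-f(\eta)\big)+\nu\sum_{x,b}\kappa(x)p_x(b)\big(f(\eta^{x,b})-f(\eta)\big)\\
&+\sum_{x,b}c_x(\eta,b)\big(f(\eta^{x,b})-f(\eta)\big).
\end{split}
\end{equation}
Here $\eta^e$ is obtained by exchanging the spins at the ends of the edge $e$, and $\eta^{x,b}$ by setting the spin at $x$ to $b$. The speed is $\nu=N^2$ unless stated otherwise. The reaction rates are the translates $c_x(\eta,b)=c(\tau_x\eta,b)$ of a fixed \emph{strictly positive} function $c$ of finitely many spins. At the sites too close to the boundary for this to make sense, we allow any rates with the same range and the same bounds.

The hydrodynamic equation of the system is
\begin{equation}\label{pde}
\partial_t\rho=\Delta_\D\rho+F(\rho),\qquad \rho=p\text{ on }\partial\D,\qquad
F(\rho)=\E_\rho\sum_b c(\eta,b)\big(\delta_b-\delta_{\eta(0)}\big),
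\end{equation}
where the spins are i.i.d.\ with law $\rho$ under $\E_\rho$. A \emph{solution} always means a mild solution with measurable initial datum $\rho_0:\D\to\cP$.

\paragraph{Cutoff phenomenon.} Write $P_t=\ee^{tL}$, let $\pi$ be the invariant law, and set
\[
\tv(t)=\max_\eta\|P_t(\eta,\cdot)-\pi\|_{\mathrm{TV}},\qquad \tmix(\epsilon)=\inf\{t:\tv(t)\le\epsilon\}.
\]
We say that there is \emph{cutoff with a bounded window} if, as $N\to\infty$, we have $\tmix(1/4)\to\infty$ while $\tmix(\epsilon)-\tmix(1-\epsilon)$ stays bounded for each fixed $\epsilon$.

\paragraph{Previous works.} For the exclusion process with reservoirs and no reaction, cutoff on the segment was conjectured by Gantert, Nestoridi and Schmid \cite{GNS}. For reservoirs of equal density it was proved in \cite{GJMM1}, and Salez \cite{Sal1} treated arbitrary networks. Tran \cite{Tran1} settled the non reversible case on the segment and proposed the study of other irreversible models, which is our starting point. See \cite{SS} for mixing bounds on general graphs, and \cite{HKS,Chen} for recent progress on the conservative process. The proofs in \cite{Sal1,Tran1} rest on negative dependence, which a reaction generally destroys.

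With reactions, the results we know of concern two species on the torus. For attractive rates in dimension one, Tanaka and Tsunoda \cite{TT} proved mixing in time $\cO(\log N)$ under a convexity assumption. Tsunoda \cite{Tsu} showed that mixing is exponentially slow in the bistable case, so some stability assumption is needed. The closest work is \cite{Tran2}, where Tran uses information percolation \cite{LS} to prove cutoff for attractive rates and $d\le2$, and pre-cutoff for $d\ge3$. The stationary fluctuations of a weakly interacting model with $d\le3$ were obtained in \cite{GJMM2} by comparison with a product measure.

\paragraph{Our contribution.} We show that stability of \eqref{pde} alone implies cutoff, and that it determines the mixing time up to an additive constant. For positive rates, this settles the case $d\ge3$ left open in \cite{Tran2}. It also removes attractiveness, and allows several species and reservoirs.

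We neither couple two copies of the process nor compare it with a reference measure. In the spirit of Bakry and \'Emery \cite{BE}, we estimate the gradient of $P_tf$. Fast stirring forces this gradient to vary slowly in space. It therefore feels the reaction only through local averages, in which influences of opposite signs cancel. What remains is the linearization of \eqref{pde}.

\subsection{Results}
Let $\T=\{v\in\R^S:\sum_av(a)=0\}$. Our assumption concerns only the equation \eqref{pde}.

\medskip\noindent\textbf{Assumption (H).} \emph{There is a stationary solution $\rho_*$ such that $\sup_{\rho_0}\|\rho_t-\rho_*\|_\infty\to0$ as $t\to\infty$. Moreover, the operator $\LL=\Delta_\D+F'(\rho_*)$ on $L^2(\D;\T)$, with zero boundary values, has its spectrum in $\{\operatorname{Re}z<0\}$.}
\medskip

Let $-\lambda$ be the largest real part of an eigenvalue of $\LL$. Let $k+1$ be the size of the largest Jordan block among the eigenvalues with this real part. Thus $k=0$ when these eigenvalues are semisimple.

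\begin{theorem}[Main theorem]\label{main}
Assume \textup{(H)}. In every dimension, and for every fixed $\epsilon\in(0,1)$,
\[
\tmix(\epsilon)=\frac d{2\lambda}\log N+\frac k\lambda\log\log N+\cO(1).
\]
In particular, there is cutoff with a bounded window.
\end{theorem}

To state a more precise version, let
\[
t^*=\inf\{t\ge0:\|\ee^{t\LL}\|\le N^{-d/2}\}.
\]

\begin{theorem}[Non asymptotic estimates]\label{nonas}
Assume \textup{(H)}. There are $C$ and $N_0$, depending only on the model, such that for all $N\ge N_0$ and $\epsilon\in(0,1)$,
\[
t^*-C\Big(1+\log\frac1{1-\epsilon}\Big)\le\tmix(\epsilon)\le t^*+C\Big(1+\log\frac1\epsilon\Big).
\]
Moreover, $\Var_\pi(f)\le C\sum_{x,b}\pi\big[(f(\eta^{x,b})-f(\eta))^2\big]$ for every $f$.
\end{theorem}

Theorem \ref{main} follows from this and from the estimate
\begin{equation}\label{tstar}
t^*=\frac d{2\lambda}\log N+\frac k\lambda\log\log N+\cO(1),
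\end{equation}
proved in Section \ref{sec:tstar}. With two species, $\rho$ is a number in $[0,1]$, and the assumption becomes explicit.

\begin{corollary}\label{two}
Let $|S|=2$. Suppose that \eqref{pde} has only one stationary solution $\rho_*$, and that the lowest eigenvalue $\lambda$ of $-\Delta_\D-F'(\rho_*)$ is positive. Then $\tmix(\epsilon)=\frac d{2\lambda}\log N+\cO(1)$. On the torus, this applies whenever $F$ has a single zero $\rho_*$ in $[0,1]$ and this zero is simple, with $\lambda=|F'(\rho_*)|$. On the cube, it applies for every $p$ whenever $\max F'<d\pi^2$.
\end{corollary}

The diffusive scaling is not needed for the cutoff itself. The next result concerns a fixed particle system, in the rapid stirring regime of Durrett and Neuhauser \cite{DN}.

\begin{theorem}[Fixed stirring speed]\label{fixed}
Suppose that $F$ has a zero $\rho_*\in\cP$ at which all eigenvalues of $F'$ have negative real part. Suppose also that the solutions of $\partial_t\rho=\Delta\rho+F(\rho)$ on $\R^d$ satisfy $\sup_{\rho_0}\|\rho_t-\rho_*\|_\infty\to0$. Then for every sufficiently large fixed $\nu$, the process on the torus has cutoff with a bounded window as $N\to\infty$.
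\end{theorem}

Theorem \ref{crit} below gives a criterion for a bounded window on any graph of bounded degree.

Our proofs use the positivity of the reaction rates. The result of \cite{Tran1} is therefore not a special case, although $\lambda$ tends to its constant $\pi^2$ when $d=1$ and the rates are scaled down to zero. We do not determine the limit profile, nor the location of the cutoff in Theorem \ref{fixed}.

\paragraph{Structure of the proofs.} Section \ref{sec:pre} sets up the gradient calculus on a general network. Section \ref{sec:up} contains the main estimate, Proposition \ref{inter}, and the upper bound. Section \ref{sec:low} proves the lower bound and Theorem \ref{fixed}. Section \ref{sec:tstar} collects the facts about \eqref{pde} that we use.

\section{Preliminary}\label{sec:pre}
\subsection{Framework and some definitions}
In this section $L$ is given by \eqref{gen} on any connected graph with $n\ge2$ vertices, with any $\nu\ge1$ and any $p_x\in\cP$. We fix a number $K\ge1$ that bounds the degrees, $|S|$ and $\kappa$. We assume that $c_x(\eta,b)\in[1/K,K]$, and that $c_x$ depends only on the spins within distance $K$ of $x$. We put
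\[
m=\min(\nu,n).
\]
The positive constants $C,c$ may change from line to line. They depend only on $K$ in statements about general networks, and on the model otherwise. We write $e(x)$ for the image of $x$ under the transposition of the ends of $e$.

\paragraph{Fields.} A \emph{field} is a map $\psi:V\to\T$. Fields carry the $\ell^2$ inner product $\ip\cdot\cdot$ and norm $\|\cdot\|$. Set
\[
\Delta\psi(x)=\sum_{y\sim x}(\psi(y)-\psi(x))-\kappa(x)\psi(x),\qquad \cE(\psi)=-\ip\psi{\Delta\psi}.
\]

\paragraph{Gradients.} Let $\nabla_xf(\eta)$ be the orthogonal projection of $(f(\eta^{x,a}))_{a\in S}$ onto $\T$. Then
\begin{equation}\label{grad}
f(\eta^{x,b})-f(\eta)=\ip{\nabla_xf(\eta)}{\delta_b-\delta_{\eta(x)}}.
\end{equation}
We apply $\nabla_x$ coordinatewise to vector valued functions. Since $\nabla_xf$ does not depend on $\eta(x)$, we have $\nabla_x\nabla_xf=0$. Define the following functions of $\eta$:
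\begin{gather*}
A(f)=\sum_x|\nabla_xf|^2,\qquad B(f)=\sum_{x,z}|\nabla_x\nabla_zf|^2,\qquad B_0(f)=\sum_{\dist(x,z)\le K}|\nabla_x\nabla_zf|^2,\\
D(f)=\sum_{x,e}|\nabla_{e(x)}f(\eta^e)-\nabla_xf(\eta)|^2+\sum_x\kappa(x)|\nabla_xf|^2,\qquad \cA(f)=A(f)+m^{-1/4}B(f).
\end{gather*}
Let $\Gamma(f)=L(f^2)-2fLf$, which is the sum of the squared jumps of $f$ weighted by their rates. Then
\begin{equation}\label{basic}
A(f)\le K\,\Gamma(f),\qquad \Gamma(f)\le C(\nu D(f)+A(f)),\qquad \cE(\nabla f)\le C(D(f)+B_0(f)).
\end{equation}
The first bound holds because the reaction rates are at least $1/K$. For the other two, take an edge $e=\{x,y\}$ and note that
\begin{gather*}
f(\eta^e)-f(\eta)=\ip{\nabla_yf(\eta^e)-\nabla_xf(\eta)}{\delta_{\eta(x)}-\delta_{\eta(y)}},\\
|\nabla_yf(\eta^e)-\nabla_yf(\eta)|\le\sqrt2\,|\nabla_x\nabla_yf(\eta)|.
\end{gather*}

\paragraph{The linearized equation.} Let $r_y(\eta)=\sum_bc_y(\eta,b)(\delta_b-\delta_{\eta(y)})$. Define linear maps on $\T$ by
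\[
J_{xy}(\eta)v=\sum_av(a)\,r_y(\eta^{x,a}),\qquad J_x=\sum_yJ_{xy}.
\]
They are bounded, and $J_{xy}=0$ if $\dist(x,y)>K$. On the lattice, away from the boundary, translation invariance gives $\E_\rho J_x=F'(\rho)$.

Given an initial law $\mu$, let $\sJ_s(x)=\mu P_s[J_x]$, and let $\cU^\mu_s\phi=\psi_s$ be the solution of
\begin{equation}\label{lin}
\partial_s\psi_s=\nu\Delta\psi_s+\sJ_s\psi_s,\qquad\psi_0=\phi.
\end{equation}
Since $\sJ$ is bounded,
\begin{equation}\label{energy}
\|\psi_s\|^2+\int_0^s\nu\cE(\psi_r)\,dr\le C\ee^{Cs}\|\phi\|^2,\qquad \nu\cE(\psi_s)\le C\ee^{Cs}s^{-1}\|\phi\|^2.
\end{equation}
The first bound follows by differentiating $\|\psi_s\|^2$. The second follows from Duhamel's formula and $\|(-\nu\Delta)^{1/2}\ee^{s\nu\Delta}\|\le s^{-1/2}$.

\subsection{Some elementary estimates}
The transition probabilities of the walk that crosses each edge at rate $\nu$ are at most $C((1+\nu t)^{-1/2}+1/n)$. This is the standard heat kernel bound on connected graphs of bounded degree. Now let $X,X'$ be two distinct particles carried by the stirring. The occupation variables of the set $\{X_t,X'_t\}$ are negatively correlated \cite[Chapter VIII]{Lig}. Summing over pairs of nearby sites gives
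\begin{equation}\label{meet}
\mathbb P(\dist(X_t,X'_t)\le K)\le C\big((1+\nu t)^{-1/2}+1/n\big).
\end{equation}
The same bound holds on $\Z^d$ without the term $1/n$.

Next, let $\mu_\theta$ be product measures whose marginals have derivative $\phi$ in $\theta$. Then
\begin{equation}\label{russo}
\frac d{d\theta}\mu_\theta[g]=\mu_\theta\ip\phi{\nabla g}.
\end{equation}
Interpolating linearly between the marginals of two Dirac masses, we get
\begin{equation}\label{diam}
|g(\eta)-g(\eta')|\le\sqrt{2n\|A(g)\|_\infty}.
\end{equation}
We also use the Efron--Stein inequality $\Var_\mu(g)\le C\mu[A(g)]$ for product measures $\mu$.

The next lemma turns a Poincar\'e inequality along the evolution into a bound on the window. Such inequalities were brought to bear on cutoff by Salez \cite{Sal2}. The argument with a moving reference measure is one we recall from Pedrotti and Salez \cite{PS}. We claim no novelty for it, and include the proof.

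\begin{lemma}[Window]\label{window}
Suppose that $\Var_\mu(g)\le C_0\,\mu[\Gamma(g)]$ for all $g$, when $\mu=\pi$ and when $\mu=P_t(\eta,\cdot)$ for any $t,\eta$. Then $\tmix(\epsilon)\le\tmix(1-\epsilon)+3C_0\log(1/\epsilon)$ for $\epsilon\le1/2$.
\end{lemma}
\begin{proof}
Let $\mu=P_t(\eta,\cdot)$, $\sigma=\mu+\pi$, $g=(\mu-\pi)/\sigma$ and $H=\frac12\sigma[g^2]$. Then $H\le\|\mu-\pi\|_{\mathrm{TV}}\le\sqrt H$. Differentiating in $t$,
\[
2H'=\sigma[2gLg-L(g^2)]=-\sigma[\Gamma(g)].
\]
Since $\mu[g]=H=-\pi[g]$, we have $\Var_\mu(g)+\Var_\pi(g)=2H(1-H)$. Hence $H'\le-H(1-H)/C_0$, so $H/(1-H)$ decays at rate at least $1/C_0$. It is at most $1/\epsilon$ at time $\tmix(1-\epsilon)$, and therefore at most $\epsilon^2$ after a further time $3C_0\log(1/\epsilon)$.
\end{proof}

\subsection{Bochner inequalities}
Let $L_0$ be the sum of the reservoir and reaction parts of $L$. For a field $u(x,\eta)$ depending on the configuration, put
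\[
\cL u(x,\eta)=\nu\sum_e\big(u(e(x),\eta^e)-u(x,\eta)\big)-\nu\kappa(x)u(x,\eta)+L_0u(x,\cdot)(\eta).
\]

\begin{lemma}[Commutation]\label{comm}
We have $\nabla Lf=\cL\nabla f+J^*\nabla f+R(f)$, where $\|R(f)\|^2\le C(D(f)+B_0(f))$ pointwise.
\end{lemma}
\begin{proof}
The gradient at $x$ of $\eta\mapsto f(\eta^e)$ is $\nabla_{e(x)}f(\eta^e)$. A reservoir at $y\ne x$ commutes with $\nabla_x$, and the reservoir at $x$ contributes $-\nu\kappa(x)\nabla_xf$.

By \eqref{grad}, the reaction part of $Lf$ is $\sum_y\ip{\nabla_yf}{r_y}$. The same identity gives the product rule
\begin{equation}\label{leib}
\nabla_x(gh)=g\nabla_xh+h\nabla_xg+q_x(\nabla_xg,\nabla_xh),
\end{equation}
where $q_x$ is a bounded bilinear map that depends only on $\eta(x)$. So the gradient at $x$ of the reaction part equals
\[
\sum_y\ip{\nabla_y\nabla_xf}{r_y}+\sum_yJ_{xy}^*\nabla_yf+\cO\Big(\sum_{\dist(y,x)\le K}|\nabla_x\nabla_yf|\Big).
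\]
The first sum is the reaction part of $L$ applied to $\nabla_xf$. In the second sum, replace $\nabla_yf$ by $\nabla_xf$. The errors have total square at most $C\cE(\nabla f)$, and \eqref{basic} concludes.
\end{proof}

The following estimates hold without any stability assumption. Part (c), together with \eqref{basic}, says that the gradient varies slowly in space.

\begin{lemma}[A priori estimates]\label{apriori}
For $0\le s\le T$ and a functional $G$, write $[G]_s=P_{T-s}\big(G(P_sf)\big)$. The following hold at every $\eta$.
\begin{enumerate}
\item[(a)] $[A]_{s'}\le\ee^{C(s'-s)}[A]_s$ for $s\le s'$. In particular $A(P_Tf)\le\ee^{CT}P_TA(f)$.
\item[(b)] If $T\ge1$, then $B(P_Tf)\le C\ee^{CT}P_TA(f)$.
\item[(c)] $\int_0^T[D+B_0]_s\,ds\le C\ee^{CT}m^{-1/4}P_T\cA(f)$.
\item[(d)] $\Var_{P_T(\eta,\cdot)}(f)\le C\big([A]_0+\int_0^T[A]_s\,ds\big)$.
\item[(e)] $\cA(P_2f)\le C\|f\|_\infty^2$.
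\end{enumerate}
\end{lemma}
\begin{proof}
Note that $\frac d{ds}[G]_s=-P_{T-s}\big((L-\partial_s)G(P_sf)\big)$. Below, all functionals are evaluated at $P_sf$.

\emph{First derivatives.} Let $u=\nabla P_sf$. Since $x\mapsto e(x)$ is a bijection, expanding the squares gives $LA-2\ip u{\cL u}\ge\nu D+B/K$. Here the term $B/K$ comes from the first bound in \eqref{basic}, applied to each coordinate of $u$. By Lemma \ref{comm} and $B_0\le B$,
\[
(L-\partial_s)A\ge\nu D+\frac BK-CA-C\sqrt{A(D+B)}\ge\frac\nu2D+\frac B{2K}-CA.
\]
This proves (a), and also
\begin{equation}\label{diss}
\int_0^T(\nu[D]_s+[B]_s)\,ds\le C\Big([A]_0+\int_0^T[A]_s\,ds\Big)\le C\ee^{CT}[A]_0.
\end{equation}
We have $\Var_{P_T(\eta,\cdot)}(f)=\int_0^T[\Gamma]_s\,ds$, so (d) follows from \eqref{basic} and \eqref{diss}. For $T=1$, the same identity and (a) give
\begin{equation}\label{reverse}
\|f\|_\infty^2\ge K^{-1}\int_0^1[A]_s\,ds\ge c\,A(P_1f).
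\end{equation}

\emph{Second derivatives.} For $x\ne z$ let $U=U(x,z,\eta)=\nabla_x\nabla_zP_sf(\eta)$, and write $U_e=U(e(x),e(z),\eta^e)$. As in Lemma \ref{comm},
\[
\partial_sU=\nu\sum_e(U_e-U)-\nu(\kappa(x)+\kappa(z))U+L_0U+R_2.
\]
To bound $R_2$, apply \eqref{leib} twice to $\ip{\nabla_yP_sf}{r_y}$. The terms of $R_2$ are those in which $r_y$ is differentiated. If it is differentiated at $x$ only, then $y$ is within distance $K$ of $x$, and the term is $\cO(|\nabla_z\nabla_yP_sf|+|\nabla_x\nabla_z\nabla_yP_sf|)$. The case of $z$ is symmetric. If it is differentiated at both sites, then $y$ is near both, and the term involves derivatives of order one to three at $x,y,z$. Hence
\[
\sum_{x,z}|R_2|^2\le C(A+B+A_3),\qquad\text{where }A_3=\sum_{x,y,z}|\nabla_x\nabla_y\nabla_zP_sf|^2.
\]

We now introduce a weight that detects the diagonal. Let $I(x,z)=\mathbf 1_{\dist(x,z)\le K}$ and
\[
g(x,z)=\int_0^\infty\ee^{-t}\,\E_{x,z}[I(X_t,X'_t)]\,dt,\qquad\Lambda=\frac1{\max g},\qquad w=\frac1{1+\Lambda g}\in[\tfrac12,1].
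\]
By \eqref{meet}, $\Lambda\ge c\sqrt m$. Writing $g_e=g(e(x),e(z))$ and likewise $w_e$, we have $\nu\sum_e(g_e-g)=g-I$.

Let $B_w=\sum_{x\ne z}w|U|^2$. The contribution of the stirring to $(L-\partial_s)B_w$ is
\begin{align*}
\nu\sum_{x\ne z}\sum_e\big(w_e|U_e|^2-2w\ip U{U_e}+w|U|^2\big)&\ge\nu\sum_{x\ne z}w^2|U|^2\sum_e\Big(\frac1w-\frac1{w_e}\Big)\\
&=\sum_{x\ne z}w^2|U|^2\Lambda(I-g)\ \ge\ \frac\Lambda4B_0-B.
\end{align*}
The killing term contributes a nonnegative amount, and $L_0$ contributes at least $A_3/(2K)$. The term $R_2$ contributes at least $-C\sqrt{B(A+B+A_3)}$. Absorbing $A_3$, we obtain
\[
\frac d{ds}[B_w]_s\le-c\sqrt m\,[B_0]_s+C([A]_s+[B]_s).
\]
By (a) and \eqref{diss}, it follows that $[B_w]_T\le[B_w]_s+C\ee^{CT}[A]_0$ for every $s$. Averaging over $s\in[0,1]$ and using \eqref{diss} again proves (b). It also follows that
\[
\sqrt m\int_0^T[B_0]_s\,ds\le C[B]_0+C\ee^{CT}[A]_0.
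\]
Since $[B]_0\le m^{1/4}P_T\cA(f)$, this and \eqref{diss} prove (c). Finally, (e) follows from (a), (b) and \eqref{reverse}.
\end{proof}

Combining (a), (d) and the Efron--Stein inequality, we get, for every product measure $\mu$,
\begin{equation}\label{crude}
\Var_{\mu P_t}(g)\le C\ee^{Ct}\|A(g)\|_\infty.
\end{equation}
Here and below, Dirac masses count as product measures.

\section{The upper bound}\label{sec:up}
We first list the ingredients. The first two hold on any network.

\begin{proposition}[The gradient follows the linearized equation]\label{inter}
Let $T\ge1$ and $C_1\ge1$. Let $\mu$ be a law such that $\Var_{\mu P_s}(g)\le C_1\|A(g)\|_\infty$ for all $g$ and all $s\le T$. Then for every function $f$ and every field $\phi$,
\[
\Big|\mu\ip\phi{\nabla P_Tf}-\mu P_T\ip{\cU^\mu_T\phi}{\nabla f}\Big|\le C\ee^{CT}\sqrt{C_1}\,m^{-1/48}\,\|\phi\|\,\big(\mu P_T[\cA(f)]\big)^{1/2}.
\]
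\end{proposition}

\begin{theorem}[A criterion on general networks]\label{crit}
For all $K$ and $T\ge1$ there are $m_0,C,c>0$ with the following property. Suppose that $m\ge m_0$, and that $\|\cU^\mu_T\|\le1/2$ for every Dirac mass $\mu$. Then for all $f$, $t$, $\eta$ and $\epsilon\le1/2$,
\begin{gather*}
A(P_tf)\le C\ee^{-ct}P_tA(f),\qquad\Var_{P_t(\eta,\cdot)}(f)\le CP_tA(f)(\eta),\qquad\Var_\pi(f)\le C\pi[A(f)],\\
\tmix(\epsilon)-\tmix(1-\epsilon)\le C\log(1/\epsilon).
\end{gather*}
\end{theorem}

We now return to the lattice. To cover Theorem \ref{fixed} as well, write $\nu=M^2$. We take either the cube with $N=M$, or the torus with $N\ge M$, in which case $\D$ is the torus of side $N/M$. The constants below do not depend on $N/M$. Note that $m\ge M-1$.

The \emph{cell} of $x$ is the cube of side $1/M$ centred at $x/M$. We identify functions on $V$ with step functions on $\D$. On the part of the cube not covered by cells, we extend fields by $0$ and densities by $p$. We normalize the norm of $L^2(\D;\T)$ so that it extends the $\ell^2$ norm of fields. Lattice operators act on $L^2$ after averaging over cells.

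A site is in the \emph{bulk} if its lattice distance to the boundary is at least $M^{3/4}$. On the torus every site is in the bulk. For a solution $\rho$, let $\cV_{s,t}$ be the propagator of $\partial_t\chi=\Delta_\D\chi+F'(\rho_t)\chi$ with zero boundary values. The solution \emph{associated with} a product measure is the one whose initial datum is the step function of its marginals.

\begin{lemma}[Local equilibrium]\label{le}
Let $g$ be a local function, $\mu$ a product measure and $\rho$ the associated solution. For $t\ge1/M$, $x$ in the bulk and $y$ in the cell of $x$,
\[
\big|\mu P_t[g\circ\tau_x]-\E_{\rho_t(y)}[g]\big|\le C_g\,\ee^{Ct}M^{-c}.
\]
\end{lemma}

\begin{lemma}[Comparison of propagators]\label{prop}
Let $\mu$ be any law, $\rho$ any solution, $t_0\ge0$ and $T\ge1$. Suppose that $|\mu P_s[J_x]-F'(\rho_{t_0+s}(y))|\le\beta$ for all $s\in[1/M,T]$, all $x$ in the bulk and all $y$ in the cell of $x$. Then
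\[
\|\cU^\mu_T-\cV_{t_0,t_0+T}\|\le C\ee^{CT}(\beta+M^{-c}).
\]
\end{lemma}

The last ingredient is deterministic, and is proved in Section \ref{sec:tstar}. Put
\[
\omega(t)=(1+t)^k\ee^{-\lambda t},\qquad\text{so that}\qquad\omega(r)\,\omega(t-r)\le(1+r)^k\omega(t)\quad(0\le r\le t).
\]

\begin{lemma}[Stability]\label{stab}
Assume \textup{(H)}.
\begin{enumerate}
\item[(a)] $c\,\omega(t)\le\|\ee^{t\LL}\|\le C\omega(t)$. There is a continuous $v:\D\to\T$, compactly supported in the interior of $\D$, such that $\|\ee^{t\LL}v\|\ge c\,\omega(t)\|v\|>0$ for all large $t$.
\item[(b)] Every solution satisfies $\|\rho_t-\rho_*\|_\infty\le C\ee^{-ct}\|\rho_0-\rho_*\|_\infty$.
\item[(c)] For every solution, $\|\cV_{s,t}\|\le C\omega(t-s)$ and $\|\cV_{0,t}-\ee^{t\LL}\|\le C\omega(t)\|\rho_0-\rho_*\|_\infty$.
\item[(d)] All coordinates of $\rho_*$ are positive in the interior of $\D$.
\end{enumerate}
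\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem \ref{nonas}]
Here $M=N$, and $N$ is large.

\medskip\noindent\textbf{Step 1: estimates that are uniform in time.} Fix $T\ge1$ such that $\|\cV_{0,T}\|\le1/4$ for all solutions. By Lemmas \ref{le} and \ref{prop}, the hypothesis of Theorem \ref{crit} holds. This gives the Poincar\'e inequality in Theorem \ref{nonas}. It also gives the bound on the window, so that it suffices to prove
\begin{equation}\label{goal}
t^*-C\le\tmix(1/4)\le t^*+C.
\end{equation}
With the Efron--Stein inequality, it further gives
\begin{equation}\label{unifvar}
\Var_{\mu P_t}(g)\le C\|A(g)\|_\infty\qquad\text{for all $t\ge0$ and all product measures $\mu$.}
\end{equation}

Let $\mu$ be a product measure with associated solution $\rho$. We claim that for all $t\ge1/N$, $x$ in the bulk and $y$ in its cell,
\begin{equation}\label{unifJ}
|\mu P_t[J_x]-F'(\rho_t(y))|\le CN^{-c}.
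\end{equation}
Let $T_1=c_1\log N$ with $c_1$ small. For $t\le T_1$, the claim is Lemma \ref{le}. For $t>T_1$, condition on $\eta_{t-T_1}$ and apply Lemma \ref{le} over a time $T_1$. By Lemma \ref{stab}(b), both $\rho_t$ and the restarted solution are within $CN^{-c}$ of $\rho_*$. This proves \eqref{unifJ}.

\medskip\noindent\textbf{Step 2: linear response over long times.} Fix $f$ and put $\fa(t)=\|\cA(P_tf)\|_\infty^{1/2}$. Let $\phi$ be a field, and let $\psi_j$ be the cell average of $\cV_{0,j}\phi$. Then $\|\psi_j\|\le C\omega(j)\|\phi\|$. By \eqref{unifJ} and Lemma \ref{prop},
\[
\|\cU_1^{\mu P_j}\psi_j-\psi_{j+1}\|\le CN^{-c}\omega(j)\|\phi\|.
\]
Let $j<t$ be integers. By \eqref{unifvar}, we may apply Proposition \ref{inter} with $T=1$ to the law $\mu P_j$, the field $\psi_j$ and the function $P_{t-j-1}f$. We obtain
\[
\big|\mu P_j\ip{\psi_j}{\nabla P_{t-j}f}-\mu P_{j+1}\ip{\psi_{j+1}}{\nabla P_{t-j-1}f}\big|\le CN^{-c}\|\phi\|\,\omega(j)\,\fa(t-j-1).
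\]
Summing over $j$,
\begin{equation}\label{star}
\big|\mu\ip\phi{\nabla P_tf}-\mu P_t\ip{\psi_t}{\nabla f}\big|\le CN^{-c}\|\phi\|\sum_{j<t}\omega(j)\,\fa(t-j-1).
\end{equation}

\noindent\textbf{Step 3: the sharp decay of the gradient.} In \eqref{star}, take the supremum over Dirac masses $\mu$ and unit fields $\phi$. Lemma \ref{apriori}(b) gives $m^{-1/4}B(P_tf)\le Cm^{-1/4}\fa(t-1)^2$, which is absorbed by the term $j=0$. Hence
\[
\fa(t)\le C\omega(t)\fa(0)+CN^{-c}\sum_{j<t}\omega(j)\,\fa(t-j-1).
\]
For $t\le\frac d\lambda\log N$ we have $\sum_{j<t}\omega(j)\omega(t-j-1)\le C(\log N)^{k+1}\omega(t)$. By induction on $t$,
\begin{equation}\label{sharp}
\fa(t)\le C\omega(t)\,\fa(0)\qquad\text{for all integers }0\le t\le\tfrac d\lambda\log N.
\end{equation}
Apply this to $P_2f$, where $0\le f\le1$. By Lemma \ref{apriori}(e) and \eqref{diam},
\[
\tv(t+2)\le\sup_{0\le f\le1}\max_{\eta,\eta'}|P_{t+2}f(\eta)-P_{t+2}f(\eta')|\le CN^{d/2}\omega(t).
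\]
By Lemma \ref{stab}(a), the right side is less than $1/4$ for some integer $t\le t^*+C$. This is the upper bound in \eqref{goal}.
\end{proof}

We now prove Proposition \ref{inter}, Theorem \ref{crit}, and Lemmas \ref{le} and \ref{prop}.

\begin{proof}[Proof of Proposition \ref{inter}]
Normalize so that $\|\phi\|=1$ and $\mu P_T[\cA(f)]=1$. In this proof, $\lesssim$ hides a factor $C\ee^{CT}$. Start the process from $\mu$, and write
\[
u_s=\nabla P_{T-s}f(\eta_s),\qquad R_s=R(P_{T-s}f)(\eta_s),\qquad\psi_s=\cU^\mu_s\phi.
\]
Set $\ell=\lceil m^{1/12}\rceil$ and $\gamma=m^{1/24}$.

Partition $V$ into connected \emph{blocks} with sizes in $[\ell,C\ell]$. To do so, repeatedly cut off from a rooted spanning tree a minimal subtree with at least $\ell$ vertices, and attach what remains to a neighbouring block. Let $\Pi$ be the averaging over blocks. The Poincar\'e inequality in each block gives $\|\chi-\Pi\chi\|^2\le C\ell^2\cE(\chi)$ for every field $\chi$. So by Lemma \ref{apriori}, Lemma \ref{comm}, \eqref{basic} and \eqref{energy},
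\begin{equation}\label{reg}
\begin{gathered}
\E\|u_s\|^2\lesssim1,\qquad\int_0^T\E\|R_s\|^2ds\lesssim m^{-1/4},\\
\int_0^T\big(\E\|u_s-\Pi u_s\|^2+\|\psi_s-\Pi\psi_s\|^2\big)ds\lesssim\ell^2m^{-1/4}.
\end{gathered}
\end{equation}

\noindent\textbf{Step 1: a random test field.} The operator $\cL$ moves the site and the configuration together, so it pairs exactly with a field carried by the stirring. Accordingly, let $\tilde\psi$ start from $\phi$ and evolve as follows.
\begin{itemize}
\item When the edge $e$ is stirred, its two values of $\tilde\psi$ are exchanged.
\item When the reservoir at $x$ acts, $\tilde\psi(x)$ is set to $0$.
\item At the times $s$ of an independent Poisson process of rate $\gamma$, the whole field is reset to $\psi_s$.
\item Between these events, $\partial_s\tilde\psi_s=\sJ_s\psi_s$.
\end{itemize}
Let $\zeta_s=\tilde\psi_s-\psi_s$. By \eqref{lin}, $\partial_s\E\zeta_s=(\nu\Delta-\gamma)\E\zeta_s$, so $\E\zeta_s=0$.

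For any field $u(x,\eta)$, the exchanges, reservoirs and reactions act on $\ip{\tilde\psi}{u(\cdot,\eta)}$ with generator $\ip{\tilde\psi}{\cL u(\cdot,\eta)}$. By Lemma \ref{comm}, this term cancels in the following derivative, where $J=J(\eta_s)$:
\begin{equation}\label{deriv}
\frac d{ds}\E\ip{\tilde\psi_s}{u_s}=\E\Big[\ip{(\sJ_s-J)\psi_s}{u_s}-\ip{J\zeta_s}{u_s}-\ip{\tilde\psi_s}{R_s}-\gamma\ip{\zeta_s}{u_s}\Big].
\end{equation}

\noindent\textbf{Step 2: the covariance of $\zeta$.} Fix an orthonormal basis of $\T$, and work with one coordinate of $\zeta$ and $\psi$ at a time. The field $\zeta$ has a deterministic drift and makes three kinds of jumps:
\begin{itemize}
\item at rate $\nu$, to $\zeta\circ e+g_e$, where $g_e=\psi\circ e-\psi$;
\item at rate $\nu\kappa(x)$, to $\zeta\mathbf 1_{V\setminus\{x\}}+g_x$, where $g_x=-\psi(x)\mathbf 1_{\{x\}}$;
\item at rate $\gamma$, to $0$.
\end{itemize}
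Let $\Sigma_s=\E[\zeta_s\otimes\zeta_s]$, a function on $V\times V$. Since $\E\zeta_s=0$, the terms linear in $\zeta$ disappear from its derivative, and
\[
\partial_s\Sigma_s=(Q-\gamma)\Sigma_s+\nu\sum_eg_e\otimes g_e+\nu\sum_x\kappa(x)\,g_x\otimes g_x.
\]
Here $Q$ generates the stirring of a pair of sites with killing at the reservoirs, which is a contraction of $\ell^1(V\times V)$. Each $g_e$ is supported on two sites, so the source has $\ell^1$ norm at most $4\nu\cE(\psi_s)$. Therefore
\[
\|\Sigma_s\|_1\le4\int_0^s\ee^{-\gamma(s-r)}\nu\cE(\psi_r)\,dr.
\]
For this coordinate, $\E\|\zeta_s\|^2\le\|\Sigma_s\|_1$. Also $\E\|\Pi\zeta_s\|^2\le\|\Sigma_s\|_1/\ell$, because the entries of $\Pi$ are at most $1/\ell$. We sum over the coordinates and use \eqref{energy}. At the time $T$, we use its first bound on $[0,1/2]$ and its second on $[1/2,T]$. This gives
\begin{equation}\label{zeta}
\int_0^T\E\|\zeta_s\|^2ds\lesssim\frac1\gamma,\qquad\int_0^T\E\|\Pi\zeta_s\|^2ds\lesssim\frac1{\gamma\ell},\qquad\E\|\zeta_T\|^2\lesssim\frac1\gamma.
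\end{equation}

\noindent\textbf{Step 3: the four terms.} Integrate \eqref{deriv} over $[0,T]$, and use the Cauchy--Schwarz inequality with \eqref{reg} and \eqref{zeta}. The second term is $\lesssim\gamma^{-1/2}$, and the third is $\lesssim m^{-1/8}$. For the fourth, write $\ip\zeta u=\ip{\Pi\zeta}u+\ip\zeta{u-\Pi u}$. This bounds it by $\gamma^{1/2}(\ell^{-1/2}+\ell m^{-1/8})$.

In the first term, replace $\psi_s$ and $u_s$ by $\Pi\psi_s$ and $\Pi u_s$, at a cost $\lesssim\ell m^{-1/8}$. The matrix $\sJ_s-J$ can then be replaced by its block average. Each entry of the block average of $J$ has $\|A(\cdot)\|_\infty\le C/\ell$, and its mean is the corresponding entry for $\sJ_s$. By hypothesis, its variance is at most $CC_1/\ell$. Since $\psi_s$ is deterministic, the remaining term is $\lesssim\sqrt{C_1/\ell}$.

Finally, replacing $\tilde\psi_T$ by $\psi_T$ in $\E\ip{\tilde\psi_T}{u_T}$ costs $\lesssim\gamma^{-1/2}$. With our choice of $\ell$ and $\gamma$, all these errors are $\lesssim\sqrt{C_1}\,m^{-1/48}$.
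\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Apply Proposition \ref{inter} to a Dirac mass, with $C_1=C\ee^{CT}$ from \eqref{crude}, and take the supremum over unit fields $\phi$. We get
\[
\sqrt{A(P_Tf)}\le\big(\tfrac12+C\ee^{CT}m^{-1/48}\big)\sqrt{P_T\cA(f)}.
\]
With Lemma \ref{apriori}(b), this gives $\cA(P_Tf)\le\frac12P_T\cA(f)$ if $m_0$ is large. We iterate this inequality, and use Lemma \ref{apriori}(a) and (b) for the first unit of time and for the remainder. The result is $A(P_tf)\le C\ee^{-ct}P_tA(f)$.

Lemma \ref{apriori}(d) now gives the variance bound for $P_t(\eta,\cdot)$, and letting $t\to\infty$ gives it for $\pi$. Since $A\le K\Gamma$, Lemma \ref{window} applies.
\end{proof}

The two remaining lemmas use classical arguments, see \cite{DFL,DP}. We need the following consequence of the local central limit theorem \cite{LL}:
\begin{equation}\label{lclt}
\|\ee^{t\nu\Delta}-\ee^{t\Delta_\D}\|\le C(\nu t)^{-1/2},\qquad\text{as operators on }L^2\text{ and on }L^\infty.
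\end{equation}
On $\R^d$, this is the bound on the $L^1$ distance between the lattice kernel and the Gaussian kernel. It passes to the torus by periodization, and to the cube by odd reflection.

\begin{proof}[Proof of Lemma \ref{le}]
Let $h=1/M$, so that $\nu h=M$, and let $\bar\rho_t(x)=\E[\delta_{\eta_t(x)}]$.

\medskip\noindent\textbf{Step 1: factorization.} We show that for $t\ge h$ and $x$ in the bulk,
\begin{equation}\label{fact}
\big|\E[g(\tau_x\eta_t)]-\E_{\bar\rho_t(x)}[g]\big|\le C_g\,\ee^{Ct}M^{-1/4}.
\end{equation}
We may take $g=\prod_i\mathbf 1\{\eta(y_i)=a_i\}$ with distinct $y_i$. Realize the reactions by thinning Poisson clocks of bounded rate. Follow the sites $x+y_i$ backwards along the stirring for a time $h$. Outside an event of probability $\cO(h)$, they meet no reaction clock and stay within distance $M^{3/4}/2$ of $x$.

On this ball let $g_i(y)=\mathbf 1\{\eta_{t-h}(y)=a_i\}$, and let $g_i=0$ on the rest of $\Z^d$. Given $\eta_{t-h}$, the mean of $g(\tau_x\eta_t)$ is then $\E\prod_ig_i(X_i(h))+\cO(h)$. Here the $X_i$ are stirring particles on $\Z^d$ started at $x+y_i$.

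Let $W_s$ be the semigroup of one such particle. Its discrete gradient satisfies $|W_sg_i(y)-W_sg_i(y')|\le C(1+\nu s)^{-1/2}$ for $y\sim y'$. On a product of functions, the generator of the stirring and that of independent walks differ only at adjacent pairs. Each such pair contributes $\nu$ times a product of two discrete gradients, times the other factors. Differentiating $\E\prod_iW_{h-s}g_i(X_i(s))$ in $s$ and using \eqref{meet}, we find
\[
\Big|\E\prod_ig_i(X_i(h))-\prod_iW_hg_i(x+y_i)\Big|\le C_g\int_0^h\frac{\nu\,ds}{(1+\nu s)^{1/2}(1+\nu(h-s))}\le C_g\frac{\log(2M)}{\sqrt M}.
\]
We may also replace $x+y_i$ by $x$ in the product, at a cost $C_gM^{-1/2}$. As a function of $\eta_{t-h}$, the variable $W_hg_i(x)$ has $\|A(\cdot)\|_\infty\le CM^{-1/2}$. By \eqref{crude}, its standard deviation is at most $C\ee^{Ct}M^{-1/4}$. By the case of a single factor, its mean is $\bar\rho_t(x)(a_i)+\cO(h)$. This proves \eqref{fact}.

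\medskip\noindent\textbf{Step 2: the density.} On the torus set $p=0$. In both geometries,
\[
\partial_t(\bar\rho_t-p)=\nu\Delta(\bar\rho_t-p)+\Delta_\D p+F(\bar\rho_t)+\mathrm{err}_t,
\]
where $\mathrm{err}_t(x)=\E[r_x(\eta_t)]-F(\bar\rho_t(x))+\cO(1/M)$ is bounded. By \eqref{fact}, it is at most $C\ee^{Ct}M^{-1/4}$ in the bulk for $t\ge h$. Moreover, $\ee^{s\nu\Delta}$ applied to the indicator of the complement of the bulk is at most $CM^{-1/4}s^{-1/2}$.

Subtract the mild formulations for $\bar\rho-p$ and $\rho-p$, and use \eqref{lclt}:
\[
\|\bar\rho_t-\rho_t\|_\infty\le\frac C{M\sqrt t}+C\ee^{Ct}M^{-1/4}+C\int_0^t\|\bar\rho_s-\rho_s\|_\infty\,ds.
\]
By Gr\"onwall's lemma, $\|\bar\rho_t-\rho_t\|_\infty\le C\ee^{Ct}M^{-1/4}$ for $t\ge h$. With \eqref{fact}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{prop}]
Let $\|\phi\|=1$, $\psi_s=\cU^\mu_s\phi$ and $\chi_s=\cV_{t_0,t_0+s}\phi$. By Duhamel's formula and \eqref{lclt},
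\[
\|\psi_s-\chi_s\|\le\frac{C\ee^{Cs}}{M\sqrt s}+\int_0^s\big\|(\sJ_r-F'(\rho_{t_0+r}))\psi_r\big\|\,dr+C\int_0^s\|\psi_r-\chi_r\|\,dr.
\]
In the first integral, the times $r\le1/M$ contribute at most $C/M$. For later times, the bulk contributes at most $C\ee^{CT}\beta$.

The one-dimensional Poincar\'e inequality with a zero boundary value shows that the sum of $|\psi_r|^2$ outside the bulk is at most $CM^{3/2}\cE(\psi_r)=CM^{-1/2}\nu\cE(\psi_r)$. By \eqref{energy}, this region contributes at most $C\ee^{CT}M^{-1/4}$. Gr\"onwall's lemma concludes.
\end{proof}

\section{The lower bound}\label{sec:low}
As in Wilson's method \cite{Wil}, we distinguish two laws by a linear statistic. The difference of its means must be tracked down to a density difference of order $N^{-d/2}$. The error in Lemma \ref{le} is too large for this, so we use \eqref{star}, whose error is relative.

\begin{proof}[Proof of the lower bound in Theorem \ref{nonas}]
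It remains to prove the lower bound in \eqref{goal}. Let $v$ be as in Lemma \ref{stab}(a), and put $\phi(x)=v(x/N)$. With our normalization, $\|v\|$ is of order $N^{d/2}$, and $\|\phi-v\|=o(N^{d/2})$.

Fix a small $\theta_0>0$. For $\theta\in[0,\theta_0]$, let $\mu_\theta$ be the product measure with marginals $\rho_*(x/N)+\theta\phi(x)$. These are probability vectors by Lemma \ref{stab}(d). The associated solution starts within $C\theta_0+o(1)$ of $\rho_*$ in $L^\infty$. Let $\cV^\theta$ be its linearized propagator.

Let $t$ be an integer with $t^*/2\le t\le t^*$. The operator $\ee^\LL$ is compact, and cell averaging converges strongly to the identity. So the cell average of $\ee^{t\LL}v=\ee^\LL\ee^{(t-1)\LL}v$ differs from $\ee^{t\LL}v$ by $o(N^{d/2}\omega(t))$. Let $g$ be this cell average, normalized to have norm $1$. Then $\ip{\ee^{t\LL}v}g\ge cN^{d/2}\omega(t)$. Consider
\[
f(\eta)=\sum_x\ip{g(x)}{\delta_{\eta(x)}},\qquad\text{for which }\nabla f=g\text{ and }\cA(f)=1.
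\]
By \eqref{russo}, \eqref{star} and \eqref{sharp},
\[
\frac d{d\theta}\mu_\theta P_t[f]=\ip{\cV^\theta_{0,t}\phi}g+\cO\big(N^{-c}(\log N)^{k+1}N^{d/2}\omega(t)\big).
\]
By Lemma \ref{stab}(c), the main term is at least $(c-C\theta_0-o(1))N^{d/2}\omega(t)$. So for $\theta_0$ small and $N$ large,
\[
\mu_{\theta_0}P_t[f]-\mu_0P_t[f]\ge cN^{d/2}\omega(t).
\]
One of these two means differs from $\pi[f]$ by at least half of this amount. By \eqref{unifvar} and Theorem \ref{crit}, the variance of $f$ is at most $C$ under each of the three laws. Chebyshev's inequality and the convexity of total variation give
\[
\tv(t)\ge1-\frac C{N^d\omega(t)^2}.
\]
By Lemma \ref{stab}(a), this exceeds $1/2$ for some integer $t\ge t^*-C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Choose an inner product on $\T$ for which $F'(\rho_*)$ is strictly dissipative. After a fixed time, $F'(\rho_t)$ is uniformly strictly dissipative for every solution on $\R^d$, and in particular for the periodic ones. An energy estimate then gives $T\ge1$ such that $\|\cV_{0,T}\|\le1/4$ for all solutions on all tori. By Lemmas \ref{le} and \ref{prop}, Theorem \ref{crit} applies when $\nu$ is large and $N\ge\sqrt\nu$. So the window is bounded.

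It remains to show that $\tmix(1/4)\to\infty$ for such a fixed $\nu$. Suppose that $\tmix(1/4)\le t_0$ along a subsequence. Take species $a\ne b$, and start from the constant configurations $a$ and $b$. At a time $t\ge t_0$, the two laws are at distance at most $1/2$. By \eqref{crude}, the fraction of sites of species $a$ has variance $\cO(N^{-d})$ under both. So its two means differ by $\cO(N^{-d/2})$.

Let $N\to\infty$, and let $g(\eta)=\mathbf 1\{\eta(0)=a\}$. By translation invariance and finite speed of propagation, the process on $\Z^d$ satisfies $P_tg(a)=P_tg(b)$ for all $t\ge t_0$.

On the other hand, $L$ is a sum of bounded local operators, each of which enlarges the support of a function by a bounded number of sites. Hence $\|L^jg\|_\infty\le C_\nu^{\,j}\,j!$. Since $\partial_t^jP_tg=P_tL^jg$, both sides of the last equality are real analytic on $[0,\infty)$. So they agree at $t=0$, which is false.
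\end{proof}

\section{The computation of $t^*$}\label{sec:tstar}
\begin{proof}[Proof of Lemma \ref{stab}]
(a) The operator $\LL$ is a bounded perturbation of the Laplacian. It therefore has compact resolvent and generates an analytic semigroup. Let $z_1,\dots,z_q$ be its eigenvalues with real part $-\lambda$, and $\Pi_1,\dots,\Pi_q$ their spectral projections on the complexified space. Then
\[
\ee^{t\LL}=\frac{t^k}{k!}\sum_j\ee^{z_jt}(\LL-z_j)^k\Pi_j+o(\omega(t))
\]
in operator norm, see \cite[Chapter 1]{Hen}. This gives the upper bound on $\|\ee^{t\LL}\|$. For some $j$, the operator $(\LL-z_j)^k\Pi_j$ is nonzero. By density, it does not vanish on some continuous real $v$ with compact support in the interior of $\D$. Applying $\Pi_j$ to $\ee^{t\LL}v$ gives both lower bounds.

(b) The operator $\ee^\LL$ maps $L^2$ boundedly into $L^\infty$, so $\ee^{t\LL}$ also decays exponentially on $L^\infty$. Since $F$ is a polynomial, the principle of linearized stability \cite[Chapter 5]{Hen} gives (b) for initial data in an $L^\infty$ neighbourhood of $\rho_*$. By (H), all solutions reach this neighbourhood by a fixed time. Up to that time, Gr\"onwall's lemma suffices.

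(c) Let $\beta=\|\rho_0-\rho_*\|_\infty\le C$. By Duhamel's formula and (b),
\[
\|\cV_{s,t}-\ee^{(t-s)\LL}\|\le C\beta\int_s^t\omega(t-r)\,\ee^{-cr}\,\|\cV_{s,r}\|\,dr.
\]
So $y(t)=\|\cV_{s,t}\|/\omega(t-s)$ satisfies $y(t)\le C+C\int_s^t\ee^{-cr}(1+r)^ky(r)\,dr$, and is bounded. Inserting this bound in the display with $s=0$ gives the second claim.

(d) The positivity of the rates gives $F(\rho)(a)\ge c-C\rho(a)$. Hence $(C-\Delta_\D)\rho_*(a)\ge c$, and the maximum principle concludes.
\end{proof}

\begin{proof}[Proof of \eqref{tstar}]
By Lemma \ref{stab}(a), $\omega(t^*)$ is of order $N^{-d/2}$. That is,
\[
\lambda t^*-k\log(1+t^*)=\tfrac d2\log N+\cO(1).
\]
It follows that $t^*$ is of order $\log N$. Substituting this in the logarithm gives \eqref{tstar}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
For two species, \eqref{pde} is a scalar equation with $F(0)>0>F(1)$. It obeys the comparison principle whether or not the particle system is attractive. The solutions started from $0$ and from $1$ bound all the others. They are monotone in time, and converge uniformly to the smallest and the largest stationary solution. If there is only one stationary solution, it therefore attracts all solutions uniformly. The operator $\LL$ is self-adjoint, so (H) holds with $k=0$, and Theorem \ref{main} applies.

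On the torus, the solutions started from $0$ and $1$ are constant in space and converge to zeros of $F$. If the zero is unique and simple, then it is the only stationary solution and $F'(\rho_*)<0$.

On the cube, suppose that $\max F'<d\pi^2$. The difference $w$ of two stationary solutions vanishes on the boundary and satisfies
\[
d\pi^2\int w^2\le\int|\nabla w|^2\le(\max F')\int w^2,
\]
so $w=0$. Finally, $\lambda\ge d\pi^2-\max F'>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BE} D. Bakry and M. \'Emery. Diffusions hypercontractives. \emph{S\'eminaire de Probabilit\'es XIX}, Lecture Notes in Math. 1123, 1985.
\bibitem{Chen} J. P. Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304.
\bibitem{DFL} A. De Masi, P. A. Ferrari and J. L. Lebowitz. Reaction-diffusion equations for interacting particle systems. \emph{J. Stat. Phys.} 44, 1986.
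\bibitem{DP} A. De Masi and E. Presutti. \emph{Mathematical Methods for Hydrodynamic Limits}. Lecture Notes in Math. 1501, 1991.
\bibitem{DN} R. Durrett and C. Neuhauser. Particle systems and reaction-diffusion equations. \emph{Ann. Probab.} 22, 1994.
\bibitem{GNS} N. Gantert, E. Nestoridi and D. Schmid. Mixing times for the simple exclusion process with open boundaries. arXiv:2003.03781.
\bibitem{GJMM1} P. Gon\c calves, M. Jara, R. Marinho and O. Menezes. Sharp convergence to equilibrium for the SSEP with reservoirs. Preprint, 2021.
\bibitem{GJMM2} P. Gon\c calves, M. Jara, R. Marinho and O. Menezes. CLT for NESS of a reaction-diffusion model. \emph{Probab. Theory Related Fields}, 2024.
\bibitem{Hen} D. Henry. \emph{Geometric Theory of Semilinear Parabolic Equations}. Lecture Notes in Math. 840, 1981.
\bibitem{HKS} J. Hermon, G. Kozma and J. Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187.
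\bibitem{LL} G. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{Lig} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{LS} E. Lubetzky and A. Sly. Information percolation and cutoff for the stochastic Ising model. \emph{J. Amer. Math. Soc.} 29, 2016.
\bibitem{PS} F. Pedrotti and J. Salez. The local product condition implies cutoff. Preprint, 2026. (Cited from memory, for attribution only.)
\bibitem{Sal1} J. Salez. Universality of cutoff for exclusion with reservoirs. arXiv:2201.03463.
\bibitem{Sal2} J. Salez. Cutoff for non-negatively curved Markov chains. \emph{J. Eur. Math. Soc.} 26, 2024.
\bibitem{SS} L. J. Schulman and A. Sinclair. Mixing times and spectra of non-equilibrium symmetric exclusion processes on general graphs. arXiv:2607.22991.
\bibitem{TT} R. Tanaka and K. Tsunoda. Glauber-exclusion dynamics: rapid mixing regime. \emph{Electron. J. Probab.} 27, 2022.
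\bibitem{Tran1} H.-Q. Tran. Cutoff for the non reversible SSEP with reservoirs. Preprint, 2022.
\bibitem{Tran2} H.-Q. Tran. Cutoff for the Glauber-exclusion process in the full high-temperature regime: an information percolation approach. Preprint, 2023.
\bibitem{Tsu} K. Tsunoda. Exponentially slow mixing and hitting times of rare events for a reaction-diffusion model. \emph{ALEA} 19, 2022.
\bibitem{Wil} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004.
\end{thebibliography}
\end{document}
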